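\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title{Elastic hypersurfaces and phase transitions}
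\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Euler's elastica problem in higher dimensions, namely the minimization of the total squared curvature among clamped hypersurfaces of given area in $\R^{n+1}$. For $n=2$ this is the Poisson problem for the Willmore energy. Suppose that the boundary spans a unique area minimizer, which is smooth and strictly stable, and that the clamping angle is not identically zero and never reaches $\pm\pi$. We prove that for every area slightly above the least one there is exactly one global minimizer among oriented immersed hypersurfaces of all topological types. It is smooth and embedded, and its boundary layer is the borderline elastica. No symmetry or smallness of the boundary data is assumed. The proof turns the Modica--Mortola structure found by Miura for planar curves into an exact calibration on the space of points and normals.
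\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the higher-dimensional counterpart of Euler's elastica problem. Among immersed hypersurfaces $\Sigma$ in $\R^{n+1}$ with given area, given boundary and given unit normal along the boundary, one minimizes the \emph{bending energy}
\[
\cB[\Sigma]=\int_\Sigma|A|^2,
\]
where $A$ is the second fundamental form. If $n=2$ and the topology is fixed, then $\cB$ is equivalent to the Willmore energy, and this is the \emph{Poisson problem} for clamped elastic plates \cite{DPR}.

For curves all critical points are explicit, and the difficulty is to choose among them. For hypersurfaces there is no such list. Competitors may intersect themselves and have any topology, and no maximum principle is available. Moreover, $\cB$ is scale invariant for $n=2$ and supercritical for $n\geq3$. Thus even the existence of a smooth minimizer is an issue, and very little is known about uniqueness.

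Miura \cite{Mi} proved uniqueness for planar curves with boundary angles of opposite signs in the \emph{straightening} regime, where the length is close to the least possible one. Our aim is to solve the straightening problem in every dimension. Here is a summary; the definitions are given in Section \ref{sec:main}.

\begin{theorem}\label{thm:intro}
Let $n\geq2$. Let $M\subset\R^{n+1}$ be a smooth, compact, embedded, strictly stable hypersurface which is the unique area minimizer with its boundary $\Gamma$. Prescribe along $\Gamma$ a smooth clamping angle $\theta:\Gamma\to(-\pi,\pi)$ relative to $M$, with $\theta\not\equiv0$. Then there is $\bar\sigma>|M|$ such that, for every $\sigma\in(|M|,\bar\sigma)$, the energy $\cB$ has a unique global minimizer $\Sigma_\sigma$ among all compact oriented immersed clamped hypersurfaces of area $\sigma$. It is smooth up to the boundary, embedded, and diffeomorphic to $M$. As $\sigma\downarrow|M|$, for every $z\in\Gamma$ the rescaled hypersurface
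\[
\frac{\Sigma_\sigma-z}{\e_\sigma},\qquad \e_\sigma:=\frac{\sigma-|M|}{4\sqrt2\int_\Gamma\sin^2\frac\theta4},
\]
converges locally smoothly to the product of $T_z\Gamma$ and the borderline elastica with initial angle $\theta(z)$.
\end{theorem}

The angle may be large, may vanish, and may change sign. The minimizer is in general not a graph over $M$. For $n=2$ it is also the unique minimizer of the Willmore energy in its topological class.

As in \cite{Mi}, we call the above problem \emph{inextensible}, and we solve it through the \emph{extensible} problem of minimizing
\[
\cE_\e[\Sigma]=\e^2\cB[\Sigma]+|\Sigma|
\]
without area constraint. This is the energy of a membrane under high tension. For small $\e$ we obtain existence, uniqueness, a complete asymptotic expansion of the minimizer, and a global stability inequality.

The rest of this section describes the background and the method. Section \ref{sec:main} contains the precise statements, which are proved in Sections \ref{sec:model}--\ref{sec:inext}.

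\subsection{Clamped elastic surfaces: earlier work}

For $n=2$, Nitsche \cite{Ni} obtained existence and uniqueness in a class of graphs with small boundary data. For general data, Sch\"atzle \cite{Sc} constructed possibly branched Willmore surfaces, and Eichmann \cite{Ei} treated the Helfrich energy. Da Lio, Palmurella and Rivi\`ere \cite{DPR} minimized $\cB$ among disks of prescribed area. Their minimizer may have branch points and is $C^{1,\alpha}$ up to the boundary. The remaining uniqueness theorems that we know of concern rigid situations, such as boundary data taken from a plane or a sphere \cite{Da,Pa}. For $n\geq3$ we know of no existence theory for smooth minimizers with large data.

The closest work on our limit is that of Deckelnick, Doemeland and Grunau \cite{DDG}. They minimize the Willmore energy plus a multiple of the area among surfaces of revolution, and prove convergence to an area-minimizing catenoid as the multiple tends to infinity. In our setting symmetry is a conclusion: a unique minimizer inherits every symmetry of the data.

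For curves, the uniqueness theorem of \cite{Mi} was extended to boundary angles of equal sign by Miura and Wheeler \cite{MW}; see also \cite{SS}. First order $\Gamma$-limits are computed in \cite{BLNS}. These arguments use one-dimensional tools, such as elliptic functions or the tangential angle as a parameter.

\subsection{Phase transition: an exact calibration}

Suppose for a moment that $M$ is flat with normal $e$. Every competitor satisfies $\int_\Sigma\nu\cdot e=|M|$, so
\[
\frac{\cE_\e[\Sigma]-|M|}{\e}=\int_\Sigma\Big(\e|\nabla\nu|^2+\frac{1-\nu\cdot e}{\e}\Big).
\]
This is a Modica--Mortola energy \cite{MM} for the Gauss map on a varying domain. For curves this observation, and the identification of the transition layer with the borderline elastica, are due to Miura \cite{Mi}. It determines the minimal energy to first order, which is far from enough for uniqueness. Indeed, changing a surface in a ball of radius $\e$ affects the energy only at order $\e^n$.

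We therefore look for an inequality with no error at all. In the spirit of Weierstrass's field theory and of calibrations \cite{HL}, we construct a null Lagrangian, depending on the point and the normal, which lies below the energy density and touches it exactly along one critical hypersurface. It is assembled from three pieces. At distance of order $\e$ from $\Gamma$ we use the Modica--Mortola inequality, made strict by an explicit Lyapunov function. At intermediate distances we use a conical calibration, which plays the role of Hardy's inequality. In the bulk we use a strict calibration of $M$. A small correction then makes the inequality exact. The same calibration gives the linear estimate needed to construct the critical hypersurface, so no regularity theory for minimizers is required.

\subsection{Related ideas and remarks}

Our boundary layer expansions follow the method of Vishik and Lyusternik \cite{VL}. The passage from a neighborhood of $M$ to the whole space is in the spirit of White \cite{Wh}. The coordinates $(a,b)$ in Section \ref{sec:model} reflect the relation between the borderline elastica and a straight line through bicycle paths; see \cite{ABLMS}.

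We do not treat degenerate area minimizers or the angle $\pm\pi$. For the Willmore energy, in contrast to $\cB$, we do not decide whether competitors of higher genus than $M$ can do better.

\section{Preliminaries and main results}\label{sec:main}

Let $n\geq2$. For a hypersurface with unit normal $\nu$ we put $A=d\nu$ and $H=\tr A$. We write $|\Sigma|$ for the area, counted with multiplicity. The positive constants $c,C$ may change from line to line and do not depend on $\e$. We fix a smooth even function $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$.

Let $M\subset\R^{n+1}$ be a smooth compact embedded hypersurface with unit normal $\nu_M$ and no closed component. Let $\Gamma=\partial M$, and let $\eta_M$ be the inner unit conormal. Our hypotheses are the following.
\begin{itemize}
\item[(H1)] $M$ is minimal, and the first Dirichlet eigenvalue of $L_M=-\Delta-|A_M|^2$ is positive.
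\item[(H2)] $M$ is the only minimizer of mass among integral currents with the same oriented boundary.
\end{itemize}

\begin{remark}
Both hypotheses hold for smooth compact domains in a hyperplane and for smooth minimal graphs over convex domains. If $n\leq6$, every smooth connected oriented $\Gamma$ bounds a smooth embedded area minimizer \cite{HS}. Pushing $\Gamma$ slightly inward along it produces a boundary satisfying (H1) and (H2), by domain monotonicity of the eigenvalue and unique continuation (cf.\ \cite{Mo}). Thus the hypotheses hold for a dense set of connected boundaries in these dimensions.
\end{remark}

We identify the normal plane of $\Gamma$ at $z$ with $\mathbb C$ through $\eta_M(z)=1$ and $\nu_M(z)=i$. Fix $\theta\in C^\infty(\Gamma;(-\pi,\pi))$ and set
\[
\eta_\Gamma=e^{i\theta},\qquad \nu_\Gamma=ie^{i\theta},\qquad \Theta=4\sqrt2\int_\Gamma\sin^2\frac\theta4 .
\]
An \emph{admissible hypersurface} is a compact $n$-manifold $\Sigma$ with a $C^2$ immersion $X:\Sigma\to\R^{n+1}$ and a continuous unit normal $\nu$, such that $X$ maps $\partial\Sigma$ diffeomorphically onto $\Gamma$, and the inner conormal and the normal along $\partial\Sigma$ are $\eta_\Gamma$ and $\nu_\Gamma$. The manifold is arbitrary and need not be connected. We write $\cA$ for the set of admissible hypersurfaces modulo reparameterization. The \emph{lift} of $\Sigma$ is $\widehat\Sigma=(X,\nu)(\Sigma)\subset\R^{n+1}\times\Sn$.

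\begin{definition}[Borderline elastica, cf.\ \cite{Mi}]
For a number $\theta\in(-\pi,\pi)$ and $t\geq0$, let
\[
\vartheta_\theta(t)=4\arctan\Big(e^{-t/\sqrt2}\tan\frac\theta4\Big),\qquad
\gamma_\theta(t)=t+2\sqrt2\big(e^{i\theta/2}-e^{i\vartheta_\theta(t)/2}\big).
\]
We call $\gamma_\theta$ the \emph{borderline elastica with initial angle $\theta$}, and put $C_\theta=\gamma_\theta([0,\infty))\times\R^{n-1}$.
\end{definition}

One checks that $\vartheta_\theta'=-\sqrt2\sin(\vartheta_\theta/2)$ and $\gamma_\theta'=e^{i\vartheta_\theta}$, and that $\kappa=\vartheta_\theta'$ solves $2\kappa''+\kappa^3-\kappa=0$. The curve is embedded, since $\operatorname{Re}(e^{-i\theta/2}\gamma_\theta')>0$.

\subsection{Extensible problem}

Put $\rho(X)=\e+\dist(X,\Gamma)$. Given an embedded $N_\e\in\cA$ with normal $\xi$, we measure the distance to its lift by
\[
D_\e(X,\nu)=\min\Big\{1,\ \min_{P\in N_\e}\Big(\frac{|X-P|}{\rho(X)}+|\nu-\xi(P)|\Big)\Big\}.
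\]

\begin{theorem}[Uniqueness for the extensible problem]\label{thm:ext}
Assume \textup{(H1)} and \textup{(H2)}. There are $\bar\e,c>0$ and smooth embedded hypersurfaces $N_\e\in\cA$, $0<\e<\bar\e$, diffeomorphic to $M$, with the following properties.
\begin{enumerate}
\item $N_\e$ is the unique minimizer of $\cE_\e$ in $\cA$, and
\begin{equation}\label{eq:stab}
\cE_\e[\Sigma]-\cE_\e[N_\e]\geq c\int_\Sigma D_\e(X,\nu)^2\qquad\text{for all }\Sigma\in\cA.
\end{equation}
\item As $\e\to0$, $N_\e\to M$ locally smoothly away from $\Gamma$. For each $z\in\Gamma$, $(N_\e-z)/\e\to C_{\theta(z)}$ locally smoothly up to the boundary.
\item $|N_\e|=|M|+\Theta\e+O(\e^2)$ and $\e^2\cB[N_\e]=\Theta\e+O(\e^2)$.
\end{enumerate}
\end{theorem}

In fact $N_\e$ has a two-scale asymptotic expansion to all orders (Proposition \ref{prop:exact}). Under (H1) alone it is a strict local minimizer in a strong sense (Proposition \ref{prop:local}).

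\subsection{Inextensible problem}

The next theorem and Theorem \ref{thm:ext} together give Theorem \ref{thm:intro}.

\begin{theorem}[Uniqueness for the inextensible problem]\label{thm:inext}
Assume \textup{(H1)}, \textup{(H2)} and $\theta\not\equiv0$. There is $\bar\sigma>|M|$ such that for each $\sigma\in(|M|,\bar\sigma)$ the energy $\cB$ has a unique minimizer $\Sigma_\sigma$ in $\{\Sigma\in\cA:|\Sigma|=\sigma\}$. Moreover, $\Sigma_\sigma=N_{\e(\sigma)}$, where
\[
\e(\sigma)=\frac{\sigma-|M|}{\Theta}+O\big((\sigma-|M|)^2\big),\qquad\text{and}\qquad
\cB[\Sigma_\sigma]=\frac{\Theta^2}{\sigma-|M|}+O(1).
\]
\end{theorem}

\begin{corollary}[Willmore energy]\label{cor:W}
Let $n=2$, and let $\cA'\subset\cA$ consist of the surfaces whose Euler characteristic is at least that of $M$. In Theorem \ref{thm:ext}, $N_\e$ is the unique minimizer of $\int_\Sigma(\e^2H^2+1)$ in $\cA'$. In Theorem \ref{thm:inext}, $\Sigma_\sigma$ is the unique minimizer of $\int_\Sigma H^2$ among the surfaces in $\cA'$ of area $\sigma$.
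\end{corollary}

\section{Calibration of the borderline elastica}\label{sec:model}

\subsection{Null Lagrangians}

A \emph{potential} is a $C^1$ map $\Omega(X,\nu)$ from $\R^{n+1}\times\Sn$ to the skew-symmetric matrices. We put $(\Div\Omega)_j=\sum_i\partial_{X_i}\Omega_{ij}$. Given $\e>0$, let $G(X,\nu)$ be the symmetric endomorphism of $\nu^\perp$ such that
\[
\e\langle G,T\rangle=\sum_{i=1}^n\tau_i\cdot\big(D_\nu\Omega[T\tau_i]\big)\nu
\]
for all symmetric endomorphisms $T$ of $\nu^\perp$, where $(\tau_i)$ is an orthonormal basis of $\nu^\perp$. We then define
\[
q(X,\nu)=1-\Div\Omega\cdot\nu-\tfrac14|G|^2,\qquad
\mathfrak b[\Omega]=-\int_\Gamma\eta_\Gamma\cdot\Omega(z,\nu_\Gamma)\nu_\Gamma.
\]

\begin{lemma}\label{lem:null}
On every $C^2$ hypersurface the field $\Omega(X,\nu)\nu$ is tangent, and
\begin{equation}\label{eq:point}
1+\e^2|A|^2-\dv_\Sigma(\Omega\nu)=q+|\e A-\tfrac12G|^2 .
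\end{equation}
Consequently, for every $\Sigma\in\cA$,
\begin{equation}\label{eq:null}
\cE_\e[\Sigma]=\mathfrak b[\Omega]+\int_\Sigma\big(q+|\e A-\tfrac12G|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
By skew-symmetry, $\nu\cdot\Omega\nu=0$, $\nu\cdot(\partial_{X_i}\Omega)\nu=0$ and $\sum_i\tau_i\cdot\Omega A\tau_i=0$. The chain rule therefore gives $\dv_\Sigma(\Omega\nu)=\Div\Omega\cdot\nu+\e\langle G,A\rangle$. Completing the square yields \eqref{eq:point}, and the divergence theorem yields \eqref{eq:null}.
\end{proof}

Our task is thus to find a potential with $q\geq0$, such that $q=0$ and $G=2\e A$ on the lift of one admissible hypersurface. Below, $u\wedge v$ is the matrix $w\mapsto u(v\cdot w)-v(u\cdot w)$, and $u\odot v=\frac12(u\otimes v+v\otimes u)$.

\subsection{The model potential}

Fix $\theta_1\in(0,\pi)$ with $|\theta|\leq\theta_1$ on $\Gamma$. In this subsection $\e=1$, and $\theta$ is a constant in $[-\theta_1,\theta_1]$. Write $X=(x,y,X')$, $\nu=(\nu_1,\nu_2,\nu')$, $r=\sqrt{x^2+y^2}$ and $J=e_1\wedge e_2$. For $\Omega=\Phi J$ with scalar $\Phi$ we have
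\[
G=\nabla_\nu\Phi\odot J\nu,\qquad q=1-\nabla_X\Phi\cdot J\nu-\tfrac14|G|^2 .
\]

Let $\alpha=\arccos\nu_2$ and $V(\alpha)=8\sqrt2\sin^2(\alpha/4)$. Choose a smooth $\tilde V$ on $[0,\pi]$ which equals $V$ on $[0,\theta_1]$, satisfies $0\leq\tilde V'<V'$ on $(\theta_1,\pi]$, and is constant near $\pi$. Then $\tilde V(\alpha)$ is a smooth function of $\nu_2$. Put $\mathbf n(\beta)=(-\sin\beta,\cos\beta,0)$. Choose a smooth function $\phi(\nu_1,\nu_2)$ with values in $[-\pi,\pi]$ such that $\phi(\mathbf n(\beta))=\beta$ for $\beta$ in a neighborhood of $[-\theta_1,\theta_1]$. With $a_-=\max\{-a,0\}$, define
\begin{gather*}
a+ib=x+iy+2\sqrt2\big(e^{i\phi/2}-e^{i\theta/2}\big),\qquad k=c_0a_-^3\chi(a/2)\chi(b/2),\\
R=\sqrt{(a+1)^2+b^2+k},\qquad\lambda=R-(a+1),\qquad
\mu=\tan\frac\phi4-e^{(1-R)/\sqrt2}\tan\frac\theta4 .
\end{gather*}
Here $c_0>0$ is so small that $|\partial_ak|\leq1$. Note that $R$ never vanishes, so it is comparable to $1+|a|+|b|$. For $\delta>0$ we set
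\[
\Phi_\theta=x-\tilde V(\alpha)+\delta\Lambda,\qquad\Lambda=\lambda+\frac{\mu^2}{10},\qquad\Phi_\infty=x+\delta(r-x).
\]
The function $\Phi_\theta$ depends only on $(\theta,x,y,\nu_1,\nu_2)$. It is $C^2$, and smooth on each of the sets $\{a\geq0\}$ and $\{a\leq0\}$. The part $x-\tilde V(\alpha)$ expresses the Modica--Mortola inequality, and $\Lambda$ is the Lyapunov function.

\begin{proposition}\label{prop:model}
There is $\delta_0>0$ such that for $\delta\in(0,\delta_0]$ and $|\theta|\leq\theta_1$ the potential $\Phi_\theta J$ has the following properties.
\begin{enumerate}
\item On $\widehat C_\theta$ we have $q=0$, $G=2A$, $\Phi_\theta=x-V(\alpha)$, and $a$ is the arc length parameter of $\gamma_\theta$. Elsewhere $q>0$. Near each point of $\widehat C_\theta$ we have $q\geq c\dist(\cdot,\widehat C_\theta)^2$.
\item There is $R_0$ such that, for $r\geq R_0$, $k=0$ and $|\partial_{x,y}^j\partial_{\theta,\nu}^l(\Phi_\theta-\Phi_\infty)|\leq C_{jl}r^{-j}$ for all $j,l$. As $r\to\infty$, $G-G_\infty\to0$ uniformly, where $G_\infty$ is smooth for $r>0$, is homogeneous of degree zero in $(x,y)$, and satisfies
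\begin{equation}\label{eq:cone}
1-\nabla\Phi_\infty\cdot J\nu-\tfrac14|G_\infty|^2\geq c\Big(|\nu-e_2|^2+\frac{y^2+x_-^2}{r^2}\Big).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the case $\delta=0$.} Let $q_0,G_0$ correspond to $\delta=0$. For $0<\alpha<\pi$ we have
\[
|J\nu|^2=1-|\nu'|^2,\quad(\nabla\alpha\cdot J\nu)^2=1-\frac{|\nu'|^2}{\sin^2\alpha},\quad V'(\alpha)^2=4(1-\nu_2)\geq2\sin^2\alpha.
\]
Since $2|u\odot v|^2=|u|^2|v|^2+(u\cdot v)^2$, it follows that
\begin{equation}\label{eq:q0}
q_0=\frac{V'^2-\tilde V'^2}{4}+\frac{\tilde V'^2|\nu'|^2}{8}\Big(1+\frac1{\sin^2\alpha}\Big)\geq c\big(|\nu'|^2+V'-\tilde V'\big).
\end{equation}
Thus $q_0$ vanishes exactly on the arc $\mathcal K=\mathbf n([-\theta_1,\theta_1])$. At $\nu=\mathbf n(\beta)\in\mathcal K$ we have $J\nu=(\cos\beta,\sin\beta,0)=-\mathbf n'(\beta)$ and $G_0=2\sqrt2\sin(\beta/2)J\nu\otimes J\nu$. In particular $G_0=2A$ on $\widehat C_\theta$.

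\emph{Step 2: the function $\lambda$.} Put $d=(|b|+a_-)/(1+|a|+|b|)$. We claim that
\begin{equation}\label{eq:lambda}
-\partial_a\lambda\geq cd^2,\qquad|\nabla_{a,b}\lambda|\leq Cd .
\end{equation}
We have $-\partial_a\lambda=(\lambda-\frac12\partial_ak)/R$ and $\partial_b\lambda=(b+\frac12\partial_bk)/R$. The upper bound follows since $\lambda+|\nabla k|\leq C(|b|+a_-)$. If $a\leq-2$, then $a+1+\frac12\partial_ak\leq0$, so $-\partial_a\lambda\geq1$. If $a\geq-2$, then $\lambda\geq b^2/(2R)$ and $-\partial_ak=3c_0a_-^2\chi(b/2)$. This gives the lower bound, because $\chi(b/2)=1$ for $|b|\leq2$ and $a_-\leq|b|$ otherwise.

\emph{Step 3: the Lyapunov property.} Consider the vector field
\[
\cZ u=\nabla_Xu\cdot J\nu+\tfrac12\langle G_0,\nabla_\nu u\odot J\nu\rangle ,
\]
whose coefficients depend only on $\nu$. Then
\begin{equation}\label{eq:qdelta}
q=q_0-\delta\cZ\Lambda-\tfrac14\delta^2|\nabla_\nu\Lambda\odot J\nu|^2 .
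\end{equation}
Over $\mathcal K$ we have $\cZ=\cos\beta\,\partial_x+\sin\beta\,\partial_y-\sqrt2\sin(\beta/2)\partial_\beta$. A direct computation shows that there
\begin{equation}\label{eq:flow}
\cZ a=1,\qquad\cZ b=0,\qquad\cZ\tan\frac\phi4=-\frac1{\sqrt2}\tan\frac\phi4 .
\end{equation}
If $\tilde V$ is replaced by $V$, these identities hold on a longer arc. Near $\mathcal K$ the errors in \eqref{eq:flow}, which are functions of $\nu$ alone, are therefore at most $C(|\nu'|+V'-\tilde V')$. By \eqref{eq:q0} they are at most $C\sqrt{q_0}$ on all of $\Sn$.

Regard $\Lambda$ as a function of $(a,b,\tan\frac\phi4)$. By \eqref{eq:lambda} its gradient is at most $C(d+|\mu|)$. Using $\partial_aR=1+\partial_a\lambda$ we obtain
\[
\cZ\Lambda=\Big(1+\frac{\sqrt2}{10}\mu\,e^{(1-R)/\sqrt2}\tan\frac\theta4\Big)\partial_a\lambda-\frac{\sqrt2}{10}\mu^2+O\big(\sqrt{q_0}\,(d+|\mu|)\big).
\]
Since $e^{(1-R)/\sqrt2}<2.03$ and $|\mu|<3.03$, the first bracket exceeds $1/10$. Hence \eqref{eq:lambda}, \eqref{eq:qdelta} and Young's inequality give, for small $\delta$,
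\begin{equation}\label{eq:strict}
q\geq\tfrac12q_0+c\delta(d^2+\mu^2).
\end{equation}

\emph{Step 4: conclusion.} The right side of \eqref{eq:strict} vanishes exactly when $\nu\in\mathcal K$, $b=0$, $a\geq0$ and $\phi=\vartheta_\theta(a)$, that is, on $\widehat C_\theta$. There $\Lambda$ vanishes to first order, so $q=q_0=0$ and $G=G_0=2A$. Near $\widehat C_\theta$ the functions $(a,b,\mu,\nu',X')$ are $C^1$ coordinates, and $q\geq c(a_-^2+b^2+\mu^2+|\nu'|^2)$ locally. This proves (1).

For large $r$, $\lambda$ is the function $r-x$ evaluated at the point $(a+1,b)$, which differs from $(x,y)$ by a smooth function of $(\theta,\nu)$. The second term of $\mu$ decays exponentially with all derivatives. This gives the derivative bounds in (2) and the existence of $G_\infty$. Letting $r\to\infty$ along rays in \eqref{eq:strict} yields \eqref{eq:cone}, because $q_0+\tan^2(\phi/4)\geq c|\nu-e_2|^2$.
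\end{proof}

\section{Asymptotic expansion of critical points}\label{sec:formal}

From now on (H1) is assumed. The first variation of $\cE_\e$ in a normal direction $u\nu$, with $u=du=0$ on the boundary, is $\int\cW_\e u$, where
\[
\cW_\e=H+\e^2\big(-2\Delta H-2\tr A^3+H|A|^2\big).
\]
For $\e=1$ and a cylinder over a planar curve this equals $2\kappa''+\kappa^3-\kappa$, so it vanishes on $C_\theta$. In this section we solve $\cW_\e=0$ up to an error smaller than all powers of $\e$.

\subsection{Two-scale expansions}

Let $s$ be the distance to $\Gamma$ in $M$. Let $(z,s)$ be normal coordinates on a collar $\{s\leq2s_0\}$, and put $\chi_0=\chi(s/s_0)$. Let $\cC$ be the class of families $f_\e$ of smooth, possibly vector-valued, functions on $M$, defined for small $\e$, such that for all $j,m$
\[
\Big\|f_\e-\sum_{l<j}\e^l\big(f_l+\chi_0\,g_l(z,s/\e)\big)\Big\|_{C^m(M)}=O(\e^{j-m}).
\]
Here $f_l\in C^\infty(M)$, and $g_l(z,t)$ is smooth on $\Gamma\times[0,\infty)$ and rapidly decreasing in $t$ with all derivatives. Let $\cI\subset\cC$ be the subclass with all $f_l=0$. A family is \emph{negligible} if it is $O(\e^j)$ in $C^m$ for all $j,m$.

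Taylor's formula shows that $\cC$ is closed under products and under composition with smooth functions, that $\cI$ is an ideal, and that $\chi_0s\,\cI\subset\e\cI$. Hence
\[
\cR=\cC+\e^{-1}\cI\qquad\text{and}\qquad\cC_0=\{v\in C^\infty(M):v|_\Gamma=0\}+\e\cC
\]
are $\cC$-modules. For every smooth vector field $\partial$ on $M$,
\begin{equation}\label{eq:rules}
\partial\cC_0\subset\cC,\qquad\partial\cC\subset\cR,\qquad\e\partial\cR\subset\cR,\qquad\e\cR\subset\cC.
\end{equation}
A family $f_\e\in\cR$ has an \emph{outer term} $\lim_{\e\to0}f_\e(p)$, $p\notin\Gamma$, and an \emph{inner term} $\lim_{\e\to0}\e f_\e(z,\e t)$. If both vanish, then $f_\e\in\e\cR$.

\subsection{Layered families}

Using the identification of the normal plane at $z$ with $\mathbb C$, define
\[
F^1_\e(p)=p+2\sqrt2\,\e\chi_0\big(e^{i\theta(z)/2}-e^{i\vartheta_{\theta(z)}(s/\e)/2}\big),\qquad p\in M.
\]
On $\Gamma$ we have $F^1_\e=\mathrm{id}$ and $\partial_sF^1_\e=\eta_\Gamma$. A family of maps $F_\e:M\to\R^{n+1}$ is \emph{layered} if $F_\e\in F^1_\e+\e\cC_0$ and $F_\e$ agrees with $F^1_\e$ to first order on $\Gamma$. We then write $N_\e=F_\e(M)$, denote its normal by $\xi$, and identify $N_\e$ with $M$ through $F_\e$. By \eqref{eq:rules}, $dF_\e$, $\xi$ and $\e A$ belong to $\cC$. Also $\rho$ is comparable to $\e+s$ on $N_\e$.

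We shall repeatedly use the following \emph{blow-ups}. Let $\e_j\to0$, let $X_j$ be a bounded sequence of points, and let $z_j\in\Gamma$ be nearest to $X_j$. Along a subsequence, $z_j\to z_*$ and one of the following occurs.
\begin{itemize}
\item[(I)] $\rho(X_j)/\e_j$ is bounded. We rescale by $X\mapsto(X-z_j)/\e_j$.
\item[(II)] $\rho(X_j)/\e_j\to\infty$ and $\rho(X_j)\to0$. We rescale by $X\mapsto(X-z_j)/\rho(X_j)$.
\item[(III)] $\rho(X_j)\geq c$. We do not rescale.
\end{itemize}
In (I) and (II) we take $\eta_M(z_*),\nu_M(z_*)$ as the $x$- and $y$-axes. We may assume that the rescaled points $X_j$ converge. The limit lies in $\{r=1\}$ in case (II), and off $\Gamma$ in case (III).

\begin{lemma}\label{lem:layer}
For a layered family and small $\e$, $F_\e$ is an embedding and $N_\e\in\cA$. The rescaled $N_{\e_j}$ converge locally smoothly to a limit $N_*$, which is $C_{\theta(z_*)}$ in case \textup{(I)}, up to the boundary; $\{y=0,\,x>0\}$ in case \textup{(II)}, in the region $r>0$; and $M$ in case \textup{(III)}, away from $\Gamma$. Moreover, the expansions in Theorem \ref{thm:ext}(3) hold.
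\end{lemma}

\begin{proof}
For bounded $t$ we have $F_\e(z,\e t)=z+\e\gamma_{\theta(z)}(t)+O(\e^2)$, together with all derivatives in $(z,t)$. Also $F_\e-\mathrm{id}\in\e\cC$, so $(\e+s)^{m-1}\nabla^m(F_\e-\mathrm{id})\to0$ for each $m\geq0$ when $\e\to0$ and $s/\e\to\infty$. This proves the convergence, and shows that $F_\e$ is an immersion, uniformly in $\e$. Two points with the same image are at distance $O(\e)$. On that scale $F_\e$ is $C^1$-close to an embedding of some $C_\theta$ or of a hyperplane, so the points coincide.

Let $F_1$ be the coefficient $f_1$ in the expansion of $F_\e$. On $\Gamma$ it equals $2\sqrt2(e^{i\theta/2}-1)$. Since $|\gamma_\theta'|=1$,
\begin{gather*}
\Jac F_\e\in1+\e\dv_MF_1+\e\cI+\e^2\cC,\\
\e^2|A|^2\Jac F_\e\in\chi_0\,\vartheta_{\theta(z)}'(s/\e)^2+\e\cI+\e^2\cC .
\end{gather*}
Elements of $\cI$ have integral $O(\e)$. As $M$ is minimal, $\int_M\dv_MF_1=-\int_\Gamma F_1\cdot\eta_M=\Theta$. Finally $\int_0^\infty\vartheta_\theta'^2\,dt=4\sqrt2\sin^2(\theta/4)$. The expansions follow.
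\end{proof}

\subsection{Formal solutions}

Let $\ell_\theta$ be the linearization of $\cW_1$ along $\gamma_\theta$ under normal variations. It has the form
\[
\ell_\theta\psi=2\psi''''-\psi''+K_\theta\psi,
\]
where $K_\theta$ is of second order and its coefficients decay exponentially with all derivatives.

\begin{lemma}\label{lem:ode}
Let $g(z,t)$ be smooth and rapidly decreasing, and let $v_1\in C^\infty(\Gamma)$. There is a solution of
\[
\ell_{\theta(z)}\psi=g,\qquad\psi(z,0)=\partial_t\psi(z,0)=0,
\]
of the form $\psi=v_1(z)t+w(z,t)$, where $w$ is the sum of a smooth function of $z$ and a smooth rapidly decreasing function.
\end{lemma}

\begin{proof}
The function $\tilde g=g-v_1\ell_\theta t$ is rapidly decreasing. On $[T,\infty)$, a right inverse $\mathcal G$ of $2\partial_t^4-\partial_t^2$ is obtained by convolving with $-(2\sqrt2)^{-1}e^{-|t|/\sqrt2}$ and then integrating twice from infinity. It preserves rapid decrease. For large $T$, the operator $\mathcal GK_\theta$ has norm at most $1/2$ on the space of bounded $C^2$ functions with bounded derivatives. So $\tilde w=\mathcal G(\tilde g-K_\theta\tilde w)$ has a solution depending smoothly on $z$. By the equation itself, $\tilde w$ is rapidly decreasing with all derivatives. Continue it to $t=0$ as a solution of $\ell_\theta\tilde w=\tilde g$.

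By translation invariance, $\cos\vartheta_\theta$ and $\sin\vartheta_\theta/\tan(\theta/4)$ lie in the kernel of $\ell_\theta$. The latter extends smoothly to $\theta=0$. They tend exponentially to $1$ and $0$, and their Wronskian at $t=0$ is $-2\sqrt2\cos^2(\theta/4)\neq0$. Adding a suitable combination of them to $v_1t+\tilde w$ gives the boundary conditions.
\end{proof}

\begin{proposition}\label{prop:formal}
There is a layered family $F^\infty_\e$ such that $\cW_\e[F^\infty_\e]$ is negligible.
\end{proposition}

\begin{proof}
In local coordinates, $\cW_\e[F]$ is a finite sum of terms $\Psi(dF,\e\partial dF)\,\e^l\partial^{l+1}dF$, with $\Psi$ smooth and $l\leq2$. By \eqref{eq:rules}, it lies in $\cR$ for every layered family. Its outer term is $H_M=0$, and its inner term is $\cW_1[C_\theta]=0$. Thus $\cW_\e[F^1_\e]\in\e\cR$.

Suppose that $F^j_\e$ is layered and $\e^{-j}\cW_\e[F^j_\e]\in\cR$, with outer term $f$ and inner term $g$. By (H1) we can solve $L_Mv=-f$ with $v|_\Gamma=0$. Take $w$ from Lemma \ref{lem:ode} for the data $-g$ and $v_1=\partial_sv|_\Gamma$, and put
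\[
u=v+\e\chi_0w(z,s/\e)\in\cC_0,\qquad F^{j+1}_\e=F^j_\e+\e^ju\,\xi,
\]
where $\xi$ is the normal of $F^j_\e$. Since $u=du=0$ on $\Gamma$, the new family is layered. As $d(u\xi)\in\cC$, Taylor's formula gives
\[
\cW_\e[F^{j+1}_\e]\in\cW_\e[F^j_\e]+\e^jLu+\e^{2j}\cR,
\]
where $L$ is the linearization at $F^j_\e$ under normal variations, and $Lu\in\cR$. Away from $\Gamma$ we have $F^j_\e\to\mathrm{id}$ and $u\to v$, so the outer term of $Lu$ is $L_Mv=-f$. In the blow-up (I) we have $u/\e\to v_1t+w$, so the inner term of $Lu$ is $\ell_\theta(v_1t+w)=-g$. Therefore $\cW_\e[F^{j+1}_\e]\in\e^{j+1}\cR$.

Finally, set $F^\infty_\e=F^1_\e+\sum_j\chi(\e/\e_j)(F^{j+1}_\e-F^j_\e)$, with $\e_j\downarrow0$ fast enough as in Borel's lemma. Then $F^\infty_\e-F^j_\e\in\e^j\cC$ for all $j$, and $F^\infty_\e$ has the required properties.
\end{proof}

\section{Calibration of layered hypersurfaces}\label{sec:cal}

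This section is the core of the proof. The potentials constructed here are supported in an arbitrarily thin neighborhood of $M$. We may therefore treat the components separately, and we assume that $M$ is connected.

Extend $M$ slightly to a smooth hypersurface $\tilde M$. For $X$ near $M$, let $p\in\tilde M$ be the nearest point and $y$ the signed distance. Near $\Gamma$, let $x$ be the signed distance in $\tilde M$ from $p$ to $\Gamma$, positive in $M$, and let $z\in\Gamma$ be the foot point. Put
\[
r=\sqrt{x^2+y^2},\qquad e_1=\nabla x/|\nabla x|,\qquad e_2=\nabla y,\qquad J=e_1\wedge e_2,\qquad\nu_i=\nu\cdot e_i .
\]
Then $e_1\perp e_2$, $|\nabla x|=1+O(r)$, and $r$ is comparable to $\dist(X,\Gamma)$.

\subsection{The outer potential}

\begin{lemma}\label{lem:outer}
There are a smooth compactly supported potential $\Omega_M(X)$ with $\Div\Omega_M=\nu_M$ on $M$, and numbers $r_0,r_1>0$, $\delta\in(0,\delta_0]$, such that
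\[
\Omega_0=\Omega_M+\delta\chi(r/r_0)(r-x)J
\]
satisfies
\[
1-\Div\Omega_0\cdot\nu\geq c\big(|\nu-e_2|^2+\dist(X,M)^2\big)
\]
for all $\nu\in\Sn$ and $X\in U\setminus\Gamma$, where $U=\{\dist(X,M)\leq r_1\}$.
\end{lemma}

\begin{proof}
By (H1), the solution of $L_M\varphi=1$ with $\varphi|_\Gamma=1$ is positive. Extend it to $\tilde M$ and put $Q=\nabla\log\varphi$. In the coordinates $(p,y)$ the volume density is $\omega=\det(I+yA_{\tilde M})$. Hence the field
\[
Y=\omega^{-1}\big((1+\tfrac12y^2\dv_{\tilde M}Q)\,\partial_y-yQ\big)=e_2+O(y)
\]
is divergence free. As $H^n(M;\R)=0$, we can write $Y=\Div\Omega_M$ near $M$, and then cut $\Omega_M$ off. For $p\in M$ we have $\omega=1-\frac12y^2|A_M|^2+O(y^3)$, so
\[
|Y|^2=1+y^2\big(|A_M|^2+\dv Q+|Q|^2\big)+O(y^3)=1-y^2/\varphi+O(y^3).
\]
Therefore, for $p\in M$ and small $|y|$,
\begin{equation}\label{eq:Y}
1-Y\cdot\nu=\tfrac12|\nu-Y|^2+\tfrac12(1-|Y|^2)\geq c\big(|\nu-e_2|^2+y^2\big).
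\end{equation}
For $x<0$ we still have $1-Y\cdot\nu\geq\frac12|\nu-e_2|^2-Cr$.

Let $d_0=\sqrt{1-x/r}$. Then $r-x=rd_0^2$, $\partial_x(r-x)=-d_0^2$ and $|\partial_y(r-x)|\leq\sqrt2d_0$. Since $J\nu=e_1+O(|\nu-e_2|)$, we can fix $r_0$ so small that
\[
-\Div\big((r-x)J\big)\cdot\nu\geq\tfrac12d_0^2-C|\nu-e_2|^2\qquad(0<r\leq2r_0).
\]
Where $x\geq0$, the derivative of $\chi(r/r_0)$ contributes at most $Cy^2/r_0^2$. By \eqref{eq:Y}, the claim holds for $p\in M$ if $\delta$ is small. Where $x<0$ and $r\leq r_0$ we have $d_0\geq1$, and we get the lower bound $\frac14|\nu-e_2|^2+\frac12\delta-Cr$. It remains to choose $r_1$ small.
\end{proof}

\subsection{The exact calibration}

Let $F_\e$ be layered. Extend it to $s>-c\e$, keeping its derivative bounds on the scale $\e$. Let $h$ be the signed distance to the extended hypersurface, and $\pi$ the nearest point projection. By Lemma \ref{lem:layer} and compactness, they are smooth in $\{\dist(X,N_\e)<2c_1\rho\}$ for some small $c_1>0$, with $|\nabla^jh|+|\nabla^j\pi|\leq C_j\rho^{1-j}$ for $j\geq1$. Choose a cutoff function $\zeta$ supported in this set, equal to $1$ where $\dist(X,N_\e)\leq c_1\rho$, with $|\nabla^j\zeta|\leq C_j\rho^{-j}$. We take $c_1$ so small that $\zeta$ is supported in $\{\dist(X,M)<r_1/4\}$. Fields on $N_\e$ are extended across $\Gamma$ by a bounded linear extension operator on the scale $\e$, keeping tangent fields tangent, and are then composed with $\pi$.

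\begin{proposition}\label{prop:cal}
Let $F_\e$ be layered, with $\cW_\e=\cW_\e[F_\e]$ negligible. For small $\e$ there is a potential $\Omega_\e$ such that
\begin{enumerate}
\item $q=0$ and $G=2\e A$ on $\widehat N_\e$;
\item $q\geq\zeta h\cW_\e+cD_\e^2$ on $U\times\Sn$;
\item $\Omega_\e=\Omega_0$ where $\dist(X,M)\geq r_1/4$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: gluing.} With $\delta$ as in Lemma \ref{lem:outer}, put
\[
\Omega^\circ=\Omega_0+\chi(r/\sqrt\e)\Big(\e\,\Phi_{\theta(z)}\big(x/\e,y/\e,\nu_1,\nu_2\big)-\Phi_\infty(x,y)\Big)J .
\]
For $r\leq\sqrt\e$ this equals $\Omega_M-xJ+\e\Phi_\theta J$, so $\Omega^\circ$ is $C^2$. Let $q^\circ,G^\circ$ be the associated quantities. The functions $a$ and $k$ are now evaluated at $(\theta(z),x/\e,y/\e,\nu_1,\nu_2)$.

Call a family of functions \emph{tame} if $|\partial_{x,y}^j\partial_{z,\nu}^lu|\leq C_{jl}\rho^{-j}$ near $\Gamma$, and all derivatives are bounded away from $\Gamma$. On $N_\e$ we use the same definition with $\partial_s$ in place of $\partial_{x,y}$. Elements of $\cC$ are tame. In the collar, $x\circ F_\e-s$, $y\circ F_\e$ and $z\circ F_\e-z$ are of class $\e\cC$. Hence a tame family restricts to a tame family on $\widehat N_\e$.

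By Proposition \ref{prop:model}(2), $q^\circ$ and $G^\circ$ are tame for $r\geq R_0\e$. For $r\leq R_0\e$ they are tame on each side of $\{a=0\}$. In this region $\widehat N_\e\subset\{a\geq0\}$. Indeed, $a=0$ exactly on $\partial\widehat N_\e$ by the boundary condition, and the value of $a$ at the point with coordinates $(z,\e t)$ converges to $t$ in $C^1_{\rm loc}$. Thus $q^\circ$, $\nabla_\nu q^\circ$ and $G^\circ$ are tame on $\widehat N_\e$.

\emph{Step 2: blow-up limits.} Consider a blow-up with $X_j\in U$. Since $\Div(\Omega_M-xJ)=O(r)$, along a subsequence $(q^\circ,G^\circ)$ converges near the limit point to a pair $(q_*,G_*)$, as follows.
\begin{itemize}
\item[(I)] The limit is the pair of Proposition \ref{prop:model} for $\theta(z_*)$.
\item[(II)] $G_*=\chi_*G_\infty$ and $q_*=1-\nabla\Phi_\infty\cdot J\nu-\frac14|G_*|^2$. Here $\chi_*$ is the limit of the rescaled cutoff $\chi(r/\sqrt\e)$, and takes values in $[0,1]$.
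\item[(III)] $G_*=0$ and $q_*=1-\Div\Omega_0\cdot\nu$.
\end{itemize}
By tameness the convergence is smooth, except that in case (I) it is smooth only on each side of $\{a=0\}$.

In all three cases $q_*$ vanishes on $\widehat N_*$, is positive elsewhere, and is at least $c\dist(\cdot,\widehat N_*)^2$ locally. Moreover $G_*=\lim2\e A$ on $\widehat N_*$. In case (I) this is Proposition \ref{prop:model}(1). In case (II), $q_*$ is at least the left side of \eqref{eq:cone}. On $\widehat N_*$ we have $\nabla\Phi_\infty\cdot J\nu=1$, so \eqref{eq:cone} forces $G_\infty=0$ there, while $\e A\to0$. In case (III) we use Lemma \ref{lem:outer} and the fact that $r-x$ vanishes to first order on $M\setminus\Gamma$.

Applying this to arbitrary sequences of points of $N_\e$, we see that
\[
S=2\e A-G^\circ,\qquad f=q^\circ+\tfrac14|S|^2,\qquad\nabla_\nu q^\circ
\]
tend to zero uniformly on $\widehat N_\e$. They are tame, so by interpolation all their derivatives $\rho^j\partial_s^j\partial_z^l$ tend to zero uniformly as well. We call a family $u$ \emph{small} if $\rho^j\nabla_X^j\nabla_\nu^lu\to0$ uniformly for all $j,l$. The three families above are small.

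\emph{Step 3: a divergence equation.} We claim that there is a tangent field $W$ on $N_\e$ with
\begin{equation}\label{eq:W}
\dv_{N_\e}W=f,\qquad\rho^{j-1}\nabla^jW\to0\ \text{ uniformly, for all }j\geq0.
\end{equation}
By \eqref{eq:null}, $\int_{N_\e}f=\cE_\e[N_\e]-\mathfrak b[\Omega^\circ]$. On $\partial\widehat N_\e$ we have $\Omega^\circ=\Omega_M-\e V(|\theta|)J$. Since $\eta_\Gamma\wedge\nu_\Gamma=\eta_M\wedge\nu_M=J$ on $\Gamma$, we get
\[
\mathfrak b[\Omega^\circ]=\int_M\Div\Omega_M\cdot\nu_M+\e\int_\Gamma V(|\theta|)=|M|+2\Theta\e .
\]
Hence, by Lemma \ref{lem:layer}, $f_\Gamma:=|\Gamma|^{-1}\int_{N_\e}f=O(\e^2)$.

Put $\tilde f=f\Jac F_\e$ on $M$. With $\omega_0(z,s)$ the volume density of the collar, define
\[
W_1=\frac{\chi_0}{\omega_0}\Big(-f_\Gamma+\int_0^s\tilde f\omega_0\,ds'\Big)\partial_s .
\]
By Step 2, $W_1$ satisfies the bounds in \eqref{eq:W}. The function $\tilde f-\dv_MW_1$ is supported in $\{s\geq s_0\}$, has integral zero, and tends to zero in $C^\infty$. As $M$ is connected, the Poincar\'e lemma with compact supports writes it as $\dv_MW_2$, where $W_2$ vanishes in a fixed neighborhood of $\Gamma$ and tends to zero in $C^\infty$. Then $W=dF_\e(W_1+W_2)/\Jac F_\e$ satisfies \eqref{eq:W}.

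\emph{Step 4: correction.} Extend $S$ by $S\xi=0$, and define
\[
\Omega_\e=\Omega^\circ+\zeta\,\big(\e S\nu+W+hP\big)\wedge\xi,
\]
where the tangent field $P$ is chosen below. We add the three terms in turn.

The first term vanishes on $\widehat N_\e$ and changes $G$ there by $S$. After adding it, $G=2\e A$ on $\widehat N_\e$. The left side of \eqref{eq:point} on $N_\e$ is unchanged, so now $q=f$ on $\widehat N_\e$.

The second term does not change $G$, and it adds $W$ to the field $\Omega\xi$ on $N_\e$. By \eqref{eq:point} and \eqref{eq:W}, now $q=0$ on $\widehat N_\e$.

The third term does not change $G$ either, and at points $X\in N_\e$ it changes $q$ by $P\cdot\nu$. We let $-P$ be the value of $\nabla_\nu q$ on $\widehat N_\e$ after the first two corrections. Then $q=0$ and $\nabla_\nu q=0$ on $\widehat N_\e$.

This proves (1), and (3) is clear. Since $\e\leq\rho$ and $|h|\leq C\rho$, the first two terms change $\Div\Omega$ and $G$ by small families. Hence $P$ is small, and so is the change caused by the third term.

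Now differentiate \eqref{eq:null} along a compactly supported normal variation $u\xi$ of $N_\e$. By what we have just shown, the result is $\int\cW_\e u=\int u\,\partial_hq$. Thus $\partial_hq=\cW_\e$ on $\widehat N_\e$. It follows that
\[
\hat q=q-\zeta h\cW_\e
\]
vanishes to first order on $\widehat N_\e$. Since $\zeta h\cW_\e$ is small, $\hat q$ has the same blow-up limits $q_*$ as $q^\circ$, with the same mode of convergence.

\emph{Step 5: positivity.} Suppose that (2) fails. Then there are $\e_j\to0$ and $(X_j,\nu_j)\in U\times\Sn$ with $\hat q(X_j,\nu_j)<D_{\e_j}(X_j,\nu_j)^2/j$. Pass to a blow-up in which these points converge. At the limit point $q_*\leq0$, so it belongs to $\widehat N_*$.

In a fixed neighborhood of this point choose smoothly converging coordinates in which the rescaled $\widehat N_{\e_j}$ and $\widehat N_*$ all become the same $n$-plane or half $n$-plane $\Pi$. A half-plane occurs only at a boundary point in case (I). There we take $a$ as the first coordinate, so that $\Pi\subset\{a\geq0\}$ and $\partial\Pi\subset\{a=0\}$. This is possible because $a$ vanishes on $\partial\widehat N_{\e_j}$ and its limit is the arc length on $\widehat N_*$. Near such a point $k=c_0a_-^3$, and therefore
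\[
\hat q=q_j^++a_-^2w_j,\qquad q_*=q_*^++a_-^2w_*.
\]
Here $q_j^+,q_*^+$ are computed with $k$ replaced by $0$, $q_j^+\to q_*^+$ smoothly, and $w_j\to w_*$ uniformly. At all other points of $\widehat N_*$ we use the same notation with $w_j=w_*=0$.

Both $q_j^+$ and $q_*^+$ vanish to first order on $\Pi$. Taylor's formula at the nearest point of $\Pi$, together with $a_-\leq\dist(\cdot,\Pi)$ in the boundary case, gives
\[
|\hat q-q_*|\leq o(1)\dist(\cdot,\Pi)^2 .
\]
Hence $\hat q\geq c\dist(\cdot,\Pi)^2\geq cD_{\e_j}^2$ at $(X_j,\nu_j)$ for large $j$, a contradiction.
\end{proof}

\section{Existence and uniqueness of minimizers}\label{sec:min}

\subsection{Existence of a critical hypersurface}

We first apply the calibration to the formal solution.

\begin{proposition}\label{prop:exact}
There is a layered family $F_\e$ with $\cW_\e[F_\e]=0$ for all small $\e$.
\end{proposition}

\begin{proof}
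Let $N=F^\infty_\e(M)$ be as in Proposition \ref{prop:formal}, and write $\cW=\cW_\e[F^\infty_\e]$. Let $L$ be the linearization of $u\mapsto\cW_\e[F^\infty_\e+u\xi]$ at $0$. Its principal part is $2\e^2\Delta^2$. Let $u\in C^4(N)$ satisfy $u=du=0$ on $\Gamma$, and let $\Sigma_\tau\in\cA$ be the normal graph of $\tau u$. For small $\tau$, \eqref{eq:null} and Proposition \ref{prop:cal} give
\[
\cE_\e[\Sigma_\tau]-\cE_\e[N]\geq\int_{\Sigma_\tau}\big(\tau u\cW+c\tau^2u^2\big).
\]
Up to $o(\tau^2)$, the two sides equal
\[
\tau\int_Nu\cW+\frac{\tau^2}2\int_N\big(uLu+H\cW u^2\big)\quad\text{and}\quad\tau\int_Nu\cW+\tau^2\int_N(H\cW+c)u^2 .
\]
As $H\cW$ is negligible, we conclude that $\int_NuLu\geq c\int_Nu^2$.

Now dilate by $\e^{-1}$. The dilated hypersurface has area $O(\e^{-n})$, and its geometry, including that of the boundary, is bounded to all orders uniformly in $\e$. The equation becomes $\cW_1=0$. Its linearization $\tilde L$ is uniformly elliptic and satisfies $\int u\tilde Lu\geq c\e^2\int u^2$. The Dirichlet problem for $\tilde L$ has index zero, so it is uniquely solvable. Local Schauder estimates \cite{ADN} give, with $\mathsf p=2+n/2$,
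\[
\|u\|_{C^{4,1/2}}\leq C\big(\|\tilde Lu\|_{C^{0,1/2}}+\|u\|_{L^2}\big)\leq C\e^{-\mathsf p}\|\tilde Lu\|_{C^{0,1/2}} .
\]
On a fixed ball of $C^{4,1/2}$, the nonlinear operator has uniformly bounded second derivative as a map into $C^{0,1/2}$. Its value at $0$ is smaller than every power of $\e$. The contraction principle in the ball of radius $\e^{\mathsf p+1}$ therefore gives a solution $u$ with zero Dirichlet data, whose norm is smaller than every power of $\e$. Elliptic regularity bounds $u$ in every $C^m$, uniformly in $\e$, and interpolation then shows that $u$ is negligible. Undoing the dilation, we obtain $F_\e$.
\end{proof}

From now on $N_\e=F_\e(M)$ denotes this solution.

\subsection{Minimality}

For $\Sigma\in\cA$ and $t>0$, let $\Sigma^t=\{\dist(X,M)>t\}\subset\Sigma$ and $m(t)=|\Sigma^t|$. We use two results of Federer and Fleming \cite{FF}. First, every compactly supported integral $(n-1)$-cycle of mass $\mathsf m$ in $\R^{n+1}$ bounds an integral current of mass at most $C\mathsf m^{n/(n-1)}$. Second, a sequence of integral currents with bounded mass and fixed boundary has a subsequence converging weakly to an integral current.

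\begin{proposition}\label{prop:local}
Assume \textup{(H1)}. There are $m_0,c>0$ such that, for small $\e$, \eqref{eq:stab} holds for every $\Sigma\in\cA$ with $m(r_1/2)\leq m_0$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:cal} to $F_\e$. By \eqref{eq:null}, $\cE_\e[N_\e]=\mathfrak b[\Omega_\e]$ and
\[
\cE_\e[\Sigma]-\cE_\e[N_\e]\geq\int_\Sigma q .
\]
On $U\times\Sn$ we have $q\geq cD_\e^2$. Cutting $\Omega_0$ off near $M$, we obtain a smooth compactly supported field $Y'=\Div\Omega'$, independent of $\e$, such that $q=1-Y'\cdot\nu$ wherever $\dist(X,M)\geq r_1/2$.

By the coarea formula, for almost every $t\in(r_1/2,r_1)$ the image of $\Sigma^t$ is an integral current whose boundary has mass at most $-m'(t)$. The flux of $Y'$ through a current depends only on its boundary. So the isoperimetric inequality gives
\[
\int_{\Sigma^t}Y'\cdot\nu\leq C(-m'(t))^{n/(n-1)} .
\]
Suppose that the left side exceeds $m(t)/2$ for almost every such $t$. Then $m>0$ and $-(m^{1/n})'\geq c$ almost everywhere in $(r_1/2,r_1)$. Since $m$ is nonincreasing, this is impossible when $m_0$ is small. Hence for some $t\in(r_1/2,r_1)$
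\[
\int_{\Sigma^t}q\geq\tfrac12m(t)\geq\tfrac12\int_{\Sigma^t}D_\e^2 .
\]
As $\Sigma\setminus\Sigma^t$ is mapped into $U$, \eqref{eq:stab} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ext}]
Assertions (2) and (3) follow from Lemma \ref{lem:layer}. For (1), we first claim that there is $c_2>0$ such that $|\Sigma|\geq|M|+c_2$ whenever $m(r_1/2)>m_0$. Otherwise there is a sequence of such $\Sigma_j$ with $\limsup|\Sigma_j|\leq|M|$. The associated currents have the same boundary as $M$. By compactness and (H2), a subsequence converges weakly to $M$. By lower semicontinuity of the mass in the open set $\{\dist(X,M)<r_1/2\}$, the area of $\Sigma_j$ outside this set tends to zero. This contradiction proves the claim.

For such $\Sigma$ and small $\e$, assertion (3) gives
\[
\cE_\e[\Sigma]-\cE_\e[N_\e]\geq|\Sigma|-|M|-C\e\geq c|\Sigma|\geq c\int_\Sigma D_\e^2 .
\]
Together with Proposition \ref{prop:local}, this proves \eqref{eq:stab} for all $\Sigma\in\cA$.

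If $\Sigma$ is a minimizer, then $D_\e=0$ on $\Sigma$. So $X$ is an immersion of $\Sigma$ into $N_\e$, and $\nu=\xi\circ X$. It maps the interior to the interior and the boundary to the boundary, and hence is a covering map. Every component of $N_\e$ meets $\Gamma$, and each point of $\Gamma$ has exactly one preimage. Therefore $X$ is a diffeomorphism onto $N_\e$.
\end{proof}

\section{From the extensible to the inextensible problem}\label{sec:inext}

\begin{proof}[Proof of Theorem \ref{thm:inext}]
Since $\theta\not\equiv0$, we have $\Theta>0$. Choose $\e_1\in(0,\bar\e)$ so small that $|N_\e|-|M|\geq\Theta\e/2$ for $\e\leq\e_1$, and so that the maps $F_\e$ are uniformly immersed and bounded in $C^3$ for $\e$ in compact subsets of $(0,\e_1]$.

If $\e_j\to\e$ in $(0,\e_1]$, then a subsequence of $F_{\e_j}$ converges in $C^2$ to an admissible immersion. The limit minimizes $\cE_\e$, so by uniqueness it parameterizes $N_\e$. Thus $\e\mapsto|N_\e|$ is continuous on $(0,\e_1]$, and it tends to $|M|$ as $\e\to0$.

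Put $\bar\sigma=|N_{\e_1}|$. For each $\sigma\in(|M|,\bar\sigma)$ there is $\e=\e(\sigma)\in(0,\e_1)$ with $|N_\e|=\sigma$. If $\Sigma\in\cA$ has area $\sigma$, then
\[
\e^2\big(\cB[\Sigma]-\cB[N_\e]\big)=\cE_\e[\Sigma]-\cE_\e[N_\e]\geq0,
\]
with equality only for $\Sigma=N_\e$. Finally $\e(\sigma)\leq2(\sigma-|M|)/\Theta$, and the two expansions follow from Theorem \ref{thm:ext}(3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:W}]
We have $H^2=|A|^2+2\det A$, and the geodesic curvature of $\partial\Sigma$ is determined by $\Gamma$ and $\eta_\Gamma$. By the Gauss--Bonnet theorem, $\int_\Sigma H^2-\cB[\Sigma]$ equals $4\pi$ times the Euler characteristic of $\Sigma$ plus a constant depending only on the boundary data. Since $N_\e$ is diffeomorphic to $M$,
\[
\int_\Sigma H^2-\int_{N_\e}H^2\geq\cB[\Sigma]-\cB[N_\e]\qquad\text{for all }\Sigma\in\cA'.
\]
Both assertions now follow from Theorems \ref{thm:ext} and \ref{thm:inext}.
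\end{proof}

\end{document}
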